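# Sampling Blotto Strategies: Online Subadditive Auctions from a Single Sample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a constant-competitive online algorithm for combinatorial auctions with subadditive buyers that needs only one sample per buyer, or only a random arrival order. We also attain the non-constructive $(6+\varepsilon)$ prophet inequality of Correa and Cristi in polynomial time. Finally, we improve the best truthful mechanisms for XOS and subadditive buyers by a factor of $\log\log m$.

## 1. The problem and the results

There are $n$ buyers and a set $M$ of $m$ items. Each valuation $v_i:2^M\to\mathbb R_{\ge0}$ is monotone, has $v_i(\emptyset)=0$, and is **subadditive**:
$$v_i(A\cup B)\le v_i(A)+v_i(B).$$
An **XOS** valuation is a maximum of nonnegative additive functions. This subclass includes all monotone submodular valuations. A *demand query* at prices $p$ returns a set maximizing $v_i(S)-p(S)$, where $p(S)=\sum_{j\in S}p_j$. Let $\mathrm{OPT}$ be the maximum of $\sum_i v_i(O_i)$ over disjoint sets $O_i$.

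Buyers arrive one at a time and reveal their valuations. Each must irrevocably receive a set of remaining items. An algorithm is $c$-competitive if its expected welfare is at least $\mathbb E[\mathrm{OPT}]/c$. There are three standard models.

- **Prophet:** the $v_i\sim D_i$ are independent, and the order is adversarial.
- **Single sample:** the same, but the algorithm knows only one sample from each $D_i$.
- **Secretary:** the valuations are arbitrary, $n$ is known, and the order is uniformly random.

### Previous work

This account is from memory, as I could not search the literature.

*Known distributions.* Feldman, Gravin and Lucier (SODA 2015) obtained ratio $O(\log m)$. Dütting, Kesselheim and Lucier (FOCS 2020) obtained $O(\log\log m)$, the best polynomial-time bound I know. Correa and Cristi (STOC 2023) proved that $6+\varepsilon$ is attainable. Their proof applies a fixed-point theorem to the full distributions and gives no efficient algorithm.

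*Unknown distributions.* Constant ratios were known up to the class XOS. The secretary result follows from the method of Kesselheim, Radke, Tönnis and Vöcking (ESA 2013). The single-sample result is due to Dütting, Kesselheim, Lucier, Reiffenhäuser and Singla (FOCS 2024). For subadditive buyers, a constant ratio was open in both models. I know of nothing better than the $\operatorname{poly}(\log\log m)$ obtainable from the mechanism cited next.

*Truthful mechanisms.* Following Dobzinski (STOC 2016) and Assadi and Singla (FOCS 2019), Assadi, Kesselheim and Singla (SODA 2021) obtained $O((\log\log m)^2)$ for XOS buyers and $O((\log\log m)^3)$ for subadditive buyers.

### New results

**Theorem 1.** For subadditive buyers, there is a 45-competitive algorithm in the single-sample model and in the secretary model.

**Theorem 2.** For subadditive buyers and $0<\varepsilon\le1$, there is a $(6+\varepsilon)$-competitive prophet algorithm that runs in polynomial time with demand and value queries. It uses $O(nm/\varepsilon^2)$ samples from each $D_i$ and no other knowledge of the distributions.

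**Theorem 3.** There is a polynomial-time offline mechanism that is universally truthful (truthful for every outcome of its coins) and asks each buyer at most one demand or value query. Its approximation ratio is $O(\log\log m)$ for XOS buyers and $O((\log\log m)^2)$ for subadditive buyers.

### Relation to the source

In *Sampling Equilibria*, Beaglehole, Hopkins, Kane, Liu and Lovett play exponentially large games such as Colonel Blotto by sampling a good mixed strategy instead of writing it down.

Theorems 1 and 2 resemble this: contention for items can be viewed as a Blotto-type game whose battlefields are the items. Each buyer contributes just one draw from a mixed strategy. In Theorem 1 it is an equilibrium strategy of that game. In Theorem 2 it is a fixed point of self-play that we sample without computing it. The source's samplers need payoffs that are linear across battlefields, while ours does not. Theorem 3 follows the source in using weighted majority over an exponential space, here with weights that factor across coordinates.

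## 2. Two tools

**The configuration LP.** For a set $Y$ of buyers, maximize $\sum_{i\in Y}\sum_S x_{i,S}v_i(S)$ over $x\ge0$, subject to
$$\sum_S x_{i,S}=1\quad(i\in Y),\qquad \sum_{i\in Y}\sum_{S\ni j}x_{i,S}\le1\quad(j\in M).$$
Its value $\mathrm{LP}(Y)$ is at least the optimal welfare of $Y$. An optimal solution with polynomial support can be found in polynomial time using demand and value queries (Nisan–Segal; Blumrosen–Nisan).

Fix a deterministic solver and call its output $x^Y$. Each $x_i^Y$ is a distribution over bundles. Ties are broken using only the buyers' names and valuations. Unnamed buyers can be given independent random names.

**The threshold rule** (Correa–Cristi). Fix thresholds $\theta\in\mathbb Z_{\ge0}^M$. An arriving buyer $t$ is assigned a *bid* $b_t\in\mathbb Z_{\ge0}^M$ and receives every remaining item $j$ with $b_{tj}>\theta_j$. Bids are priorities chosen by the algorithm, and nothing is paid.

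Suppose a vector $r$ is coordinatewise at least the bid of every other served buyer. Then, **in every arrival order**, buyer $t$ receives all of
$$\{j:\ r_j\le\theta_j<b_{tj}\}.\tag{1}$$

## 3. Proof of Theorem 1

Put $\lambda=8/9$ and $L=\lceil9\ln(90m)\rceil$, so that $m\lambda^{L+1}\le1/90$.

### 3.1 A Blotto game

For $S\subseteq M$, let $\mathcal P_S$ be the set of distributions of vectors $y\in\{0,\dots,L\}^S$ satisfying
$$\Pr[y_j\ge\ell]\le\lambda^\ell\qquad(j\in S,\ 0\le\ell\le L).$$
These tail bounds act as the troop budget. Coordinates may be arbitrarily correlated.

**Lemma 4.** For every subadditive $v$ and every $S$, there is $\mu_{v,S}\in\mathcal P_S$ such that, for all $\nu\in\mathcal P_S$ and independent $y\sim\mu_{v,S}$, $q\sim\nu$,
$$\mathbb E\,v(\{j\in S:y_j\ge q_j\})\ge v(S)/2.$$

*Proof.* Call the left side $g(\mu,\nu)$. It is bilinear, and $\mathcal P_S$ is a nonempty polytope. The sets $\{j:y_j\ge q_j\}$ and $\{j:q_j\ge y_j\}$ cover $S$, so subadditivity gives $g(\nu,\nu)\ge v(S)/2$. By the minimax theorem,
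$$\max_\mu\min_\nu g(\mu,\nu)=\min_\nu\max_\mu g(\mu,\nu)\ge\min_\nu g(\nu,\nu)\ge v(S)/2.\qquad\blacksquare$$

The device of copying the opponent's distribution is due to Feldman, Fu, Gravin and Lucier (STOC 2013). What matters here is that $\mu_{v,S}$ depends only on $v$ and $S$.

### 3.2 The algorithm

For now, fix all valuations. Independently place each buyer in

- the *pool* $P$, with probability $9/11$;
- the *ghosts* $G$, with probability $1/11$;
- the *real buyers* $R$, with probability $1/11$.

The algorithm sees $P\cup G$ in advance and serves only $R$. Call the buyers in $G\cup R$ *active*. The bid of each active buyer $i$ is generated with fresh randomness:

1. Form $P_i\subseteq P$ by keeping each pool member independently with probability $1/2$.
2. Draw a *request* $S_i\sim x_i^{P_i\cup\{i\}}$.
3. Draw $y_i\sim\mu_{v_i,S_i}$. Set $b_{ij}=1+y_{ij}$ for $j\in S_i$, and $b_{ij}=0$ otherwise.

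Set $\theta_j=\max_{i\in G}b_{ij}$, where an empty maximum is $0$. Serve $R$ by the threshold rule. A bid depends only on the pool and on the bidder's own valuation, so the algorithm is online.

### 3.3 Requests are valuable and rarely collide

**Lemma 5.** $\mathbb E\sum_{t\in R}v_t(S_t)\ge\mathrm{OPT}/11$.

*Proof.* Let $Y$ contain each buyer independently with probability $z=9/22$. Given $t\in R$, the set $P_t\cup\{t\}$ has the law of $Y$ given $t\in Y$. Hence
$$\mathbb E[\mathbf 1_{t\in R}\,v_t(S_t)]=\frac1{11z}\,\mathbb E\Big[\mathbf 1_{t\in Y}\sum_Sx^Y_{t,S}v_t(S)\Big].$$
Summing over $t$ gives $\mathbb E[\mathrm{LP}(Y)]/(11z)$. Restricting an optimal allocation to $Y$ shows that $\mathbb E[\mathrm{LP}(Y)]\ge z\,\mathrm{OPT}$. ∎

Now fix a buyer $t$ and an event of positive probability of the form
$$\mathcal E=\{t\in R,\ P_t=X,\ S_t=S\}.$$
We must control the competition conditionally on $\mathcal E$. This is why each buyer uses her own half of the pool. A competitor remains interchangeable with the pool members that she used and $t$ did not. The next lemma is a conditional form of the exchangeability argument of Kesselheim et al.

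**Lemma 6.** For every item $j$,
$$\sum_{s\ne t}\Pr[s\text{ is active and }j\in S_s\mid\mathcal E]\le\lambda.$$

*Proof.* Let $F=[n]\setminus(X\cup\{t\})$. Given $\mathcal E$, all members of $X$ are in the pool, and the labels of the buyers in $F$ are independent. Each buyer in $F$ is active with probability
$$\frac{2/11}{1-9/22}=\frac4{13},$$
and is in the pool with probability $9/13$. Conditioning on $S_t$ has no further effect, because $S_t$ is drawn with fresh randomness once $P_t$ is fixed.

Let $Y$ contain each member of $X$ with probability $1/2$ and each member of $F$ with probability $9/26$, independently. Take $s\in F$. Given $\mathcal E$ and that $s$ is active, $P_s\cup\{s\}$ has the law of $Y$ given $s\in Y$. The sum in the lemma therefore equals
$$\frac{4/13}{9/26}\ \mathbb E\sum_{s\in Y\cap F}\ \sum_{T\ni j}x^Y_{s,T}.$$
By the LP constraint for item $j$, this is at most $8/9$. ∎

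### 3.4 Each buyer keeps a constant fraction

Define
$$r_j=\max_{s\in R\setminus\{t\}}b_{sj},\qquad q_j=\max(r_j,\theta_j).$$
Given all labels, all sets $P_i$ and all requests, an active buyer $s$ satisfies
$$\Pr[b_{sj}\ge\ell]\le\mathbf 1_{j\in S_s}\lambda^{\ell-1}\qquad(1\le\ell\le L+1).$$
A union bound and Lemma 6 give
$$\Pr[q_j\ge\ell\mid\mathcal E]\le\lambda^\ell\qquad(1\le\ell\le L+1).$$

So, given $\mathcal E$, the vector $(\min(q_j,L))_{j\in S}$ has a law in $\mathcal P_S$. It is conditionally independent of $y_t$. It agrees with $q$ on $S$ except with probability at most $m\lambda^{L+1}\le1/90$.

Let
$$U=\{j\in S:y_{tj}\ge q_j\}=\{j:b_{tj}>q_j\}.$$
Lemma 4 and monotonicity give
$$\mathbb E[v_t(U)\mid\mathcal E]\ge\Big(\frac12-\frac1{90}\Big)v_t(S)=\frac{22}{45}v_t(S).\tag{2}$$

Next we use the mirror argument of Correa and Cristi. Write $U=W\cup W'$, where
$$W=\{j:r_j\le\theta_j<b_{tj}\},\qquad W'=\{j:\theta_j\le r_j<b_{tj}\}.$$
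Condition further on the set of active buyers and on all bids. Bids were generated without distinguishing $G$ from $R$. Hence each active $s\ne t$ is still a ghost or real with probability $1/2$, independently.

Flipping all these labels exchanges $r$ with $\theta$, and so exchanges $W$ with $W'$. The two sets therefore have the same conditional law. Subadditivity and (2) yield
$$\mathbb E[v_t(W)\mid\mathcal E]\ge\frac{11}{45}v_t(S).$$

By (1), buyer $t$ receives all of $W$. Average over $\mathcal E$, sum over $t$, and apply Lemma 5. The expected welfare is at least $\mathrm{OPT}/45$, even if the arrival order of $R$ depends on all the randomness.

### 3.5 The two models

These reductions follow Azar, Kleinberg and Weinberg (SODA 2014).

**Single sample.** Draw the labels in advance. Use the sampled valuations for $P\cup G$ and the actual valuations for $R$. Buyers outside $R$ receive nothing. This hybrid profile has law $\prod_iD_i$ and is independent of the labels. Condition on it and apply the bound above.

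**Secretary.** Draw $k\sim\mathrm{Bin}(n,10/11)$. Give nothing to the first $k$ arrivals. Place each of them in $P$ with probability $9/10$, and otherwise in $G$. The later arrivals form $R$. Since the order is uniform, the labels have exactly the required independent law.

This proves Theorem 1. ∎

## 4. Proof of Theorem 2

The game in Lemma 4 has exponential size. With more samples we can avoid solving it. We construct a law that reproduces itself when every buyer outbids a private copy of it, and we sample that law exactly.

Put $\delta=\varepsilon/50$.

**Requests.** To generate a request for buyer $i$ with valuation $v_i$, draw fresh valuations for all other buyers and solve the LP. Draw $S_i$ from buyer $i$'s distribution in the solution. With probability $\delta$, replace $S_i$ by $\emptyset$.

Let $\sigma_i$ be the law of $S_i$ when $v_i\sim D_i$. One fresh profile suffices to sample from $\sigma_i$. The profile given to the solver has law $\prod_sD_s$ for every $i$. Therefore
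$$\sum_i\Pr[j\in S_i]\le1-\delta\quad(j\in M),\qquad \sum_i\mathbb E\,v_i(S_i)\ge(1-\delta)\,\mathbb E[\mathrm{OPT}].\tag{3}$$

**Lemma 7.** There is a law $\mathcal H$ on $\mathbb Z_{\ge0}^M$ with the following properties.

**(a)** If $S_i\sim\sigma_i$ and $h^i\sim\mathcal H$, for $i\in[n]$, are mutually independent, then
$$\Big(\max_{i:\,j\in S_i}(1+h^i_j)\Big)_{j\in M}\sim\mathcal H.$$

**(b)** The restriction of $\mathcal H$ to any $X\subseteq M$ can be sampled exactly in at most $|X|/\delta$ expected *steps*. A step draws once from each $\sigma_i$ and does polynomial additional work.

*Proof.* Take the infinite rooted $n$-ary tree. Independently label the edge from each node to its $i$-th child with a set drawn from $\sigma_i$. For an item $j$, let $\mathcal T_j$ consist of the nodes reachable from the root along edges whose labels all contain $j$.

By (3), the expected number of depth-$d$ nodes of $\mathcal T_j$ is at most $(1-\delta)^d$. Thus $\mathbb E|\mathcal T_j|\le1/\delta$, and every $\mathcal T_j$ is almost surely finite. Let $\mathcal H$ be the joint law of their heights.

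The subtrees below the root are independent copies of the whole tree, and are independent of the labels on the root's edges. This proves (a).

For (b), define $\mathrm{Sample}(X)$ as follows:

1. If $X=\emptyset$, return.
2. Draw $S_i\sim\sigma_i$ for every $i$.
3. Compute $h^i=\mathrm{Sample}(X\cap S_i)$ for every $i$.
4. For each $j\in X$, return $\max_{i:\,j\in S_i}(1+h^i_j)$.

This procedure takes one step at each node of $\bigcup_{j\in X}\mathcal T_j$ and returns the required heights. ∎

Trees of resampled requests are related to Feige's offline rounding for subadditive buyers (STOC 2006).

**Algorithm.** Set $\theta=\mathrm{Sample}(M)$. When buyer $i$ arrives, generate her request $S_i$ from her actual valuation and compute $h^i=\mathrm{Sample}(S_i)$. Her bid is $1+h^i_j$ on $S_i$ and $0$ elsewhere. Apply the threshold rule. Stop allocating if the total number of steps would exceed $3m/\delta^2$.

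The algorithm runs in polynomial time and uses $O(nm/\delta^2)$ sample profiles.

**Analysis.** First ignore the step limit. Attach independent randomness to each buyer in advance. Regard $h^i$ as the restriction of a full vector with law $\mathcal H$, independent of $(v_i,S_i)$.

Fix $t$ and condition on $(v_t,S_t)$. Let $\tilde b_t$ be an independent copy of buyer $t$'s bid, generated from a fresh valuation. Put
$$r_j=\max\Big(\tilde b_{tj},\ \max_{s\ne t}b_{sj}\Big).$$
By Lemma 7(a), $r\sim\mathcal H$. Thus $r$, $\theta$ and $h^t$ are independent with the same law. By (1), buyer $t$ receives
$$W=\{j\in S_t:r_j\le\theta_j\le h^t_j\}.$$
Permuting the three vectors gives six identically distributed sets whose union is $S_t$. Subadditivity gives
$$\mathbb E[v_t(W)\mid v_t,S_t]\ge v_t(S_t)/6.$$

Now restore the step limit. The number of steps in the unlimited run does not depend on the arrival order. By Lemma 7(b) and (3), its conditional expectation is at most
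$$\frac{m+|S_t|+\sum_{s\ne t}\mathbb E|S_s|}{\delta}\le\frac{3m}\delta.$$
By Markov's inequality, the limit is exceeded with conditional probability at most $\delta$. Since $W\subseteq S_t$, this lowers our bound by at most $\delta\,v_t(S_t)$.

Summing over $t$ and using (3), the expected welfare is at least
$$\Big(\frac16-\delta\Big)(1-\delta)\,\mathbb E[\mathrm{OPT}]\ge\frac{1-7\delta}{6}\,\mathbb E[\mathrm{OPT}]\ge\frac{\mathbb E[\mathrm{OPT}]}{6+\varepsilon}.\qquad\blacksquare$$

## 5. Proof of Theorem 3

We keep the random groups and random stopping round of Assadi, Kesselheim and Singla. We replace their binary search by weighted majority, as in binary search with lies, and analyze the result by removing one buyer at a time.

Let $B=\lceil\log_2m\rceil+2$ and $K=\lceil5\log_2B\rceil=O(\log\log m)$.

### 5.1 The mechanism

With probability $1/2$, sell $M$ as one bundle in a second-price auction.

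Otherwise, label the buyers independently. A buyer gets label $0$ with probability $1/2$, and each label $k\in[K]$ with probability $1/(2K)$. Let $\psi$ be the largest $v_i(M)$ among buyers labelled $0$. If $\psi=0$, stop. Otherwise use the $B$ prices
$$\Gamma=\{2\psi,\ \psi,\ \psi/2,\ \dots,\ \psi2^{-\lceil\log_2m\rceil}\}.$$

Keep a counter $c_j(\gamma)$, initially $0$, for each item $j$ and each $\gamma\in\Gamma$. These counters represent weights $\prod_j2^{-c_j(\gamma_j)}$ on all $B^m$ price vectors. Draw $k^*$ uniformly from $[K]$. For $k=1,\dots,k^*$:

1. Let $p_j^k$ be a weighted median of $\Gamma$ under the weights $2^{-c_j(\gamma)}$.
2. Make all items available. In index order, each buyer labelled $k$ takes a demanded set of the remaining items at prices $p^k$. Let $T^k$ be the set of items sold.
3. If $j\in T^k$, increment $c_j(\gamma)$ for all $\gamma\le p^k_j$. Otherwise increment it for all $\gamma\ge p^k_j$.

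Only the sales and payments of round $k^*$ are carried out.

**Truthfulness.** Fix the coins. The second-price auction is truthful. In the other branch, a buyer not labelled $k^*$ gets nothing and pays nothing. A buyer labelled $k^*$ gets her best available bundle, and her report affects neither her prices nor the items available to her.

### 5.2 Welfare

For the analysis, run all $K$ rounds. Each round halves at least half of the weight of each item. Hence at the end $2^{-c_j(\gamma)}\le B(3/4)^K$. Since $\log_2(4/3)>2/5$,
$$c_j(\gamma)\ge K/5\qquad\text{for all }j\text{ and }\gamma.\tag{4}$$

Let $i^*$ attain $V=\max_iv_i(M)$, and assume $V>0$. Condition on the pricing branch and on $i^*$ having label $0$. This event has probability $1/4$. On it, $\psi=V$, the lowest price is at most $V/m$, and nothing sells at price $2V$.

Fix an optimal allocation $(O_i)$. For $i\ne i^*$, consider the run in which $i$'s label is replaced by $0$. In that run, define
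$$u_i^k=\max_{D\subseteq O_i\setminus T^k}\big(v_i(D)-p^k(D)\big)\ge0,\qquad \Phi_i=\sum_{k=1}^K\big(p^k(T^k\cap O_i)+u_i^k\big).$$
These quantities are independent of $i$'s actual label.

If her label is $0$, this is the actual run, so the first terms of $\Phi_i$ are actual revenue from $O_i$. If her label is $k$, the two runs agree until her turn, so her utility is at least $u_i^k$.

Let $w_k$ be the welfare of round $k$. Welfare is revenue plus utility, and the sets $O_i$ are disjoint. Therefore
$$\mathbb E\,w_{k^*}=\frac1K\,\mathbb E\sum_kw_k\ge\frac1{2K^2}\sum_{i\ne i^*}\mathbb E\,\Phi_i.\tag{5}$$

**Claim.** We always have $\Phi_i\ge\kappa\,\big(v_i(O_i)-2V|O_i|/m\big)$, where $\kappa=K/20$ for XOS buyers and $\kappa=1/2$ for subadditive buyers.

*XOS case.* Take an additive $a\le v_i$ with $a(O_i)=v_i(O_i)$. Then
$$u_i^k\ge\sum_{j\in O_i\setminus T^k}\max(a_j-p^k_j,0).$$
Consider $j\in O_i$ with $a_j\ge2V/m$. Since $a_j\le V$, some $\gamma\in\Gamma$ lies in $(a_j/4,\,a_j/2]$. In each round counted by $c_j(\gamma)$, item $j$ is either sold at a price at least $\gamma$ or unsold at a price at most $\gamma$. Either way it contributes at least $a_j/4$ to $\Phi_i$. By (4), its total contribution is at least $Ka_j/20$. Summing over such $j$ proves this case.

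*Subadditive case.* Let $\rho_j$ be the highest price at which $j$ sold, or $0$ if it never sold. Put $\gamma_j=\max(2\rho_j,\min\Gamma)$. This price lies in $\Gamma$, and $j$ never sold at a price at least $\gamma_j$. So (4) gives a round in which $j$ was unsold at a price at most $\gamma_j$.

Partition $O_i$ according to these rounds. Subadditivity gives
$$\sum_ku_i^k\ge v_i(O_i)-2\rho(O_i)-V|O_i|/m.$$
Also $\Phi_i\ge\rho(O_i)+\frac12\sum_ku_i^k$. Together these prove the claim.

By the claim, $\sum_{i\ne i^*}\Phi_i\ge\kappa(\mathrm{OPT}-3V)$. The second-price branch has welfare $V$. By (5), the overall expected welfare is at least
$$\frac V2+\frac{\kappa}{8K^2}(\mathrm{OPT}-3V)\ge\frac{\kappa}{8K^2}\,\mathrm{OPT}.$$
The ratio is therefore at most $160K$ for XOS buyers and at most $16K^2$ for subadditive buyers. ∎

## 6. What remains open

Theorems 1 and 2 settle their respective constant-factor questions, but neither algorithm is claimed to be truthful. Theorem 1 solves an exponential-size game for each buyer, and I do not know whether one sample, polynomial time and a constant ratio can be achieved together. Theorem 3 improves the known bounds but does not settle whether an efficient truthful constant approximation exists.
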